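\documentclass{amsart}
\usepackage[left=2.65cm,right=2.65cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\SS{\mathbb{S}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\curl{curl}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

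\begin{document}

\title[Isolated steady Euler flows on every closed 3-manifold]{Isolated steady Euler flows\\ on every closed 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed oriented 3-manifold carries a smooth metric for which the incompressible Euler equations have a smooth steady solution that is isolated, among smooth steady solutions, in the $C^2$-topology. On graph manifolds the solution is isolated in~$C^1$, and on the torus and the sphere the metric can be taken arbitrarily close to the standard one. The smooth examples known so far required an Anosov Reeb flow. The main step is a generic version of Grad's conjecture: for a generic metric adapted to a given steady state, any other steady state is a constant multiple of it near each of its own sheared Bernoulli tori.
\end{abstract}

\maketitle

\section{Introduction}

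Steady states of an ideal fluid are abundant in some situations and scarce in others, and much of their theory consists in telling these situations apart. On a Riemannian 3-manifold $(M,g)$ they are the solutions of
\begin{equation}\label{E.Euler}
v\times\curl v=\nabla F\,,\qquad \Div v=0\,,
\end{equation}
where $F$ is the Bernoulli function. Under a continuous symmetry, this system reduces to a scalar equation containing arbitrary functions, and solutions come in infinite-dimensional families. Without symmetry, the closed streamlines on the level sets of~$F$ impose infinitely many solvability conditions~\cite{New}. This led Grad~\cite{Grad} to expect that asymmetric solutions with nested Bernoulli tori are isolated, if they exist at all. In Euclidean space this expectation has recently been refuted~\cite{GLT,Lan,EPP}; see also~\cite{NWW}.

Whether a steady state can be isolated was asked, in two dimensions, by Drivas and Elgindi~\cite[Problem~1]{DE}. There, Enciso, Fern\'andez and Nualart~\cite{EFN} have found isolated flows with discontinuous vorticity, while the smooth case is open. Our concern is the smooth three-dimensional problem. Throughout, $M$ is closed, connected and oriented, and all metrics and steady states are of class~$C^\infty$.

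\begin{definition*}
A steady state $v_0\neq0$ is \emph{isolated in $C^k$} if every steady state in some $C^k$-neighborhood of~$v_0$ is a constant multiple of~$v_0$.
\end{definition*}

To our knowledge, the only smooth examples are those of Enciso, Kepplinger and Peralta-Salas~\cite{EKP}, who proved that an Anosov Reeb flow is isolated in~$C^1$ for a suitable metric. Such a flow forces $\pi_1(M)$ to have exponential growth~\cite{PT}, which excludes the sphere and the torus, among many other manifolds. On the flat torus they showed that the analytic steady states near certain ABC flows lie in a six-dimensional space.

Our main result is that there is no topological obstruction to isolation. Recall that $M$ is a \emph{graph manifold} if it can be cut along finitely many disjoint tori into pieces $\Sigma\times\SS^1$, with $\Sigma$ a compact orientable surface. Seifert manifolds and torus bundles are examples.

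\begin{theorem}\label{T.main}
Every closed oriented $3$-manifold $M$ admits a metric with a nonvanishing steady state that is isolated in~$C^2$. If $M$ is a graph manifold, the metric and the steady state can be chosen so that the latter is isolated in~$C^1$.
\end{theorem}

\begin{theorem}\label{T.flat}
The flat metric on $\TT^3:=(\RR/2\pi\ZZ)^3$ and the round metric on~$\SS^3$ are $C^\infty$-limits of metrics with a steady state that is isolated in~$C^1$.
\end{theorem}

In~\cite{EKP} isolation comes from robust chaos, whereas here it comes from robust integrability. To explain this, call a connected component of a level set of~$F$ on which $dF\neq0$ a \emph{regular torus} of~$v$. The union of the regular tori is open, and we call its components \emph{shells}. By Arnold's theorem~\cite[Section~II.1]{AK}, a shell has action-angle coordinates $(\theta,s)\in\TT^2\times K$, with $K$ an interval, in which $F=F(s)$, the volume form is $d\theta_1\wedge d\theta_2\wedge ds$, and
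\[
v=B(s)\cdot\pd_\theta\,,\qquad \curl v=J(s)\cdot\pd_\theta\,,\qquad \det(B,J)\neq0\,.
\]
The function $\det(B,B')$ is the \emph{shear}, and a regular torus is \emph{sheared} if the shear is nonzero on it.

Given a steady state $v_0$ on $(M,g_0)$, let $\cG=\cG(g_0,v_0)$ be the set of metrics~$g$ that have the same volume form~$\mu$ as~$g_0$ and satisfy $d(i_{v_0}g)=d(i_{v_0}g_0)$. We call these metrics \emph{adapted}. With the $C^\infty$-topology, $\cG$ is a Baire space. For every $g\in\cG$, the field $v_0$ is a steady state with the same vorticity and Bernoulli function.

\begin{theorem}\label{T.generic}
Let $v_0$ be a steady state on $(M,g_0)$, possibly zero. For all $g$ in a residual subset of~$\cG$ the following holds: if $T$ is a sheared torus of a steady state~$v$ on $(M,g)$, then $v$ is a constant multiple of~$v_0$ in a neighborhood of~$T$.
\end{theorem}

Note that $v$ is not assumed to be close to~$v_0$. Taking $v_0=0$, we find that for a generic metric with prescribed volume form no steady state has a sheared torus. The closest earlier result is due to Cardona, Duignan and Perrella~\cite{CDP}, who showed that a steady state with nonconstant~$F$ has no Killing symmetry for generic metrics in a slightly smaller adapted class. Their theorem does not restrict the other steady states.

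The proofs are organized as follows. Having a sheared torus is a $C^1$-open condition among steady states, so Theorem~\ref{T.generic} determines any nearby steady state on the shells of~$v_0$. In Section~\ref{S.manifold} we construct steady states whose shells fill a graph manifold. On an arbitrary manifold they fill finitely many solid tori, and the complement is controlled by a hyperbolicity argument related to that of~\cite{EKP}. Theorem~\ref{T.flat} is proved in Section~\ref{S.torus}. The hardest step is Theorem~\ref{T.generic}, which occupies Section~\ref{S.generic} and relies on a linear estimate proved in the Appendix.

These results fall short of what one would like in three respects. We do not know whether $C^2$ can be replaced by~$C^1$ on every manifold (see Remark~\ref{R.C2}). We do not reach the flat or round metric itself. Finally, our proof needs the competing steady states to be smooth, whereas the Anosov argument needs only a few derivatives.

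\section{Integrable and hyperbolic pieces: proof of Theorem~\ref{T.main}}\label{S.manifold}

We begin by turning Theorem~\ref{T.generic} into an isolation criterion.

\begin{proposition}\label{P.shells}
Let $v_0$ be a nonvanishing steady state and let $g\in\cG$ be as in Theorem~\ref{T.generic}. Let $V\subset M$ be a connected set which is the closure of a finite union of shells of~$v_0$, and assume that the shear has no zeros of infinite order in these shells. Then every steady state~$v$ on $(M,g)$ that is $C^1$-close enough to~$v_0$ is a constant multiple of~$v_0$ on~$V$.
\end{proposition}

\begin{proof}
Fix one of the shells, $\TT^2\times K$, and let $B_0$ and $F_0$ be the frequency and the Bernoulli function of~$v_0$. Choose $s_1<s_2$ such that $B_0(s_1)$ and $B_0(s_2)$ are independent. By~\eqref{E.Euler}, $F$ is $C^1$-close to~$F_0$ after adding a constant. Hence, for $s\in[s_1,s_2]$, the level set $\{F=F_0(s)\}$ has a component which is a graph over~$\TT^2$ close to $\TT^2\times\{s\}$, and these graphs are regular tori in a single shell of~$v$. The frequency of~$v$ on such a graph is the time average of the $\theta$-components of~$v$, so it is close to $B_0(s)$. Its direction is therefore not constant, and one of the graphs is sheared. By Theorem~\ref{T.generic}, $v=cv_0$ near this graph for some $c\neq0$. In particular, the graph is a level set of~$s$.

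Let $K'\subset K$ be the maximal open interval around this level over which $v=cv_0$, and suppose that it has an endpoint $s_0\in K$. On $T:=\{s=s_0\}$ we have $dF=c^2dF_0$, so $T$ is a regular torus of~$v$. On one side of~$T$ the shear of~$v$ is that of~$cv_0$, so it does not vanish to infinite order at~$T$. Thus the tori of~$v$ close to~$T$ on the other side are sheared. By Theorem~\ref{T.generic}, $v$ is a constant multiple of~$v_0$ on that side too, and the constant is~$c$ by continuity. This contradicts maximality, so $K'=K$.

It follows that $v=\rho v_0$ on~$V$ for a continuous function~$\rho$ with finitely many values. Since $V$ is connected, $\rho$ is constant.
\end{proof}

\subsection{Graph manifolds}

An \emph{Euler triple} $(v,\alpha,\mu)$ consists of a vector field, a 1-form and a volume form such that
\[
\alpha(v)>0\,,\qquad \cL_v\mu=0\,,\qquad i_vd\alpha=-dF
\]
for some function~$F$. Its vorticity~$\omega$ is defined by $i_\omega\mu=d\alpha$. The field $v$ is then steady for the metric $\alpha\otimes\alpha/\alpha(v)+\bar g$, where $\bar g$ is a nonnegative quadratic form with kernel $\RR v$, scaled so that the volume form is~$\mu$. We shall assemble triples from simple pieces, in the spirit of Cardona's construction of Bott integrable flows~\cite{Car}.

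A \emph{block} is a product $\Sigma\times\SS^1$ with the triple
\begin{equation}\label{E.block}
v=\pd_t+X_H\,,\qquad \alpha=F\,dt\,,\qquad \mu=\sigma\wedge dt\,.
\end{equation}
Here $\sigma$ is an area form on~$\Sigma$, $i_{X_H}\sigma=dH$, and $F=H$ is a positive Morse function that is constant and regular on each boundary circle. A block is the closure of finitely many shells. Near each boundary torus, the action-angle coordinates of~$X_H$ bring the triple to the form
\begin{equation}\label{E.neck}
v=B(s)\cdot\pd_\theta\,,\qquad \alpha=A(s)\cdot d\theta\,,\qquad \mu=d\theta_1\wedge d\theta_2\wedge ds\,,
\end{equation}
with $F'\neq0$. For data of this form, the conditions defining a triple read $A\cdot B>0$ and $F'=A'\cdot B$.

\begin{lemma}\label{L.neck}
Triples of the form~\eqref{E.neck} with $F'\neq0$, given near both ends of $\TT^2\times[0,1]$, extend together with~$F$ to a triple of the same form for which $F'$ has finitely many zeros.
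\end{lemma}

\begin{proof}
Since $A'\neq0$ near the ends, we can extend $A$ to an immersed curve in $\RR^2\setminus\{0\}$ such that $A$ and~$A'$ are independent on some interior interval. Extend $B$ so that $A\cdot B>0$, which is a convex condition. Adding to~$B$ a term that is orthogonal to~$A$ and supported in that interval, we arrange that $\varphi:=A'\cdot B$ has integral $F(1)-F(0)$. Let $\tilde\varphi$ be a function close to~$\varphi$, equal to it near the ends, with the same integral and finitely many zeros. Replacing $B$ by $B+(\tilde\varphi-\varphi)A'/|A'|^2$ completes the proof.
\end{proof}

\begin{lemma}\label{L.shear}
Given an Euler triple on~$M$ with finitely many shells, one can modify~$v$ inside the shells, keeping $\alpha$, $\mu$ and~$F$, so that the shear has only simple zeros.
\end{lemma}

\begin{proof}
Consider the Fr\'echet space of functions $\beta\in C^\infty(M)$ that vanish outside the shells and depend only on~$s$ in each of them. For small~$\beta$, $(v+\beta\omega,\alpha,\mu)$ is a triple with the same~$F$ and frequency $B+\beta J$. As $\det(B,J)\neq0$, the argument of $B+\beta J$ has nonzero derivative with respect to the value of~$\beta$. Hence, for any compact interval of values of~$s$, the functions~$\beta$ for which this argument is a Morse function on the interval form an open dense set. Baire's theorem gives the result.
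\end{proof}

Now let $M$ be a graph manifold. Make each piece a block, oriented as~$M$. After an isotopy the gluing maps are linear in the angle coordinates, so we can join the blocks by the necks of Lemma~\ref{L.neck} and then apply Lemma~\ref{L.shear}. The resulting steady state satisfies the hypotheses of Proposition~\ref{P.shells} with $V=M$. This proves the second assertion of Theorem~\ref{T.main}.

\subsection{Arbitrary manifolds}

We use two facts about the figure-eight knot. First, every closed orientable 3-manifold is a finite cover of~$\SS^3$ branched over it~\cite{HLM}. Second, its complement is $W\setminus\Gamma$, where $W$ is the mapping torus of the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of~$\TT^2$ and $\Gamma$ is the orbit of the origin~\cite[Chapter~5]{BZ}.

Let $e^{\pm\kappa}$, with $\kappa>0$, be the eigenvalues of this matrix. On~$W$, the suspension field~$v_0$, the form $dt$ and the standard volume form an Euler triple with zero vorticity. There is a frame $(v_0,e_1,e_2)$ such that
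\begin{equation}\label{E.frame}
[v_0,e_1]=-\kappa e_1\,,\qquad [v_0,e_2]=\kappa e_2\,.
\end{equation}
Near~$\Gamma$ there are coordinates $(x,y,t)$ in which $e_1=\pd_x$, $e_2=\pd_y$ and $v_0=\pd_t+\kappa(x\pd_x-y\pd_y)$.

We blow up~$\Gamma$, as in~\cite{Fri}, using the area-preserving polar coordinates
\[
x=\sqrt{2I}\cos\vartheta\,,\qquad y=\sqrt{2I}\sin\vartheta\,.
\]
This compactifies $W\setminus\Gamma$ to a manifold~$N_0$ with boundary $\{I=0\}$. Near the boundary the triple has the form~\eqref{E.block}, with $\sigma=dI\wedge d\vartheta$, $H=\kappa I\sin2\vartheta$ and $F=1$, so it is smooth on~$N_0$.

Attach the collar $\{-1\leq I\leq0\}$, and extend $H$ to it as a Morse function of $(I,\vartheta)$ that is a nonzero constant, and regular, on $\{I=-1\}$. On the collar use~\eqref{E.block} with $F:=1+e^{-1/H^2}$. As $H=0$ on $\{I=0\}$, the extended triple is smooth. The collar is the closure of finitely many shells, and near $\{I=-1\}$ the triple has the form~\eqref{E.neck} with $F'\neq0$.

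The union of $N_0$ and the collar is the exterior of the knot, so $M$ is obtained from a connected finite cover of it by attaching solid tori. Lift the triple and the frame to this cover, changing the sign of~$\mu$ if necessary. Make the solid tori blocks, join them to the cover by Lemma~\ref{L.neck}, and apply Lemma~\ref{L.shear}. We obtain a nonvanishing steady state, still called~$v_0$, and a decomposition
\[
M=N\cup V_1\cup\dots\cup V_q\,.
\]
Here $N$ is a connected finite cover of~$N_0$, on which $\curl v_0=0$, and the $V_i$ are disjoint solid tori satisfying the hypotheses of Proposition~\ref{P.shells}.

Choose $g$ as in Theorem~\ref{T.generic}, and let $v$ be a steady state on $(M,g)$ with $\|v-v_0\|_{C^2}\leq\ep$. For small~$\ep$, Proposition~\ref{P.shells} gives $v=c_iv_0$ on~$V_i$, where $c_i=1+O(\ep)$. The next lemma uses a Lyapunov quadratic form, as in~\cite{Lew}.

\begin{lemma}\label{L.hyp}
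If $\ep$ is small, every first integral $f\in C^\infty(N)$ of~$v$ that is constant on each component of~$\pd N$ is constant.
\end{lemma}

\begin{proof}
We claim that, uniformly in the interior of~$N$, the fields $[v,e_1]+\kappa e_1$ and $[v,e_2]-\kappa e_2$ have components $O(\ep)$ in the frame $(v,e_1,e_2)$. Away from~$\pd N$ this follows from~\eqref{E.frame}. Near~$\pd V_i$, put $w:=v-c_iv_0$. This field vanishes on~$V_i$ and is $O(\ep)$ in~$C^2$, so in the coordinates $(I,\vartheta,t)$
\begin{equation}\label{E.C2}
|w|+|\nabla w|\leq C\ep I\,.
\end{equation}
Each of $\pd_x,\pd_y$ has the form $O(I^{1/2})\pd_I+O(I^{-1/2})\pd_\vartheta$, and
\[
w^x=(2I)^{-1/2}\cos\vartheta\,w^I-(2I)^{1/2}\sin\vartheta\,w^\vartheta\,,
\]
with a similar formula for~$w^y$. Hence $w^x,w^y,w^t$ and their derivatives in $x$ and~$y$ are bounded by $CI^{-1}(|w|+|\nabla w|)\leq C\ep$. The claim follows.

Set $f_j:=e_jf$. Since $vf=0$, we have $vf_j=[v,e_j]f$, and so for small~$\ep$
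\[
v(f_2^2-f_1^2)\geq\kappa(f_1^2+f_2^2)\,.
\]
If $f$ is not constant, Sard's theorem provides a nonempty regular level set that does not meet~$\pd N$. It is compact and invariant, and $f_1^2+f_2^2>0$ on it. The inequality then fails at the maximum of $f_2^2-f_1^2$ on this level set.
\end{proof}

The Bernoulli function of~$v$ is constant on each~$\pd V_i$, hence on~$N$ by the lemma. As $v$ does not vanish, $\curl v=fv$ on~$N$ for a smooth function~$f$, which is a first integral because $\Div(fv)=0$. On~$\pd V_i$ we have $\curl v=c_i\curl v_0=0$, so the lemma gives $f=0$ on~$N$.

Thus $v-c_1v_0$ is curl-free and divergence-free in the interior of $N\cup V_1$, and it vanishes on~$V_1$. Locally it is the gradient of a harmonic function, so by unique continuation~\cite{Aro} it vanishes on~$N$. Therefore $c_i=c_1$ for all~$i$, and $v=c_1v_0$ on~$M$. This completes the proof of Theorem~\ref{T.main}.

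\begin{remark}\label{R.C2}
Closeness of second derivatives is used only in~\eqref{E.C2}, that is, in an arbitrarily thin neighborhood of the tori~$\pd V_i$. There the angle between $e_1$ and~$e_2$ degenerates, and closeness in~$C^1$ is not enough for our proof of Lemma~\ref{L.hyp}.
\end{remark}

\section{The torus and the sphere: proof of Theorem~\ref{T.flat}}\label{S.torus}

A residual subset of $\cG(g_0,v_0)$ accumulates at~$g_0$. It is therefore enough to exhibit steady states of the standard metrics to which Proposition~\ref{P.shells} applies with $V=M$.

On the flat torus take $v_0=(\cos x_3,\,2\sin x_3,\,0)$, whose Bernoulli function is $\frac12(1+3\sin^2x_3)$. It does not vanish, the complement of $\{x_3\in\frac\pi2\ZZ\}$ consists of four shells, and $\det(B,B')=2$.

On the round sphere write points as $(\sqrt s\,e^{i\theta_1},\sqrt{1-s}\,e^{i\theta_2})$, so that the volume form is a constant multiple of $d\theta_1\wedge d\theta_2\wedge ds$. The smooth nonvanishing field $v_0=\pd_{\theta_1}+(1+s)\pd_{\theta_2}$ is dual to $s\,d\theta_1+(1-s^2)\,d\theta_2$, so it is steady with $F'=1-2s-2s^2$. It has two shells, their union is dense, and its shear is nonzero on both.

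\section{Generic rigidity in the class of adapted metrics}\label{S.generic}

Let $\cS$ be the set of pairs $(g,v)$ such that $g\in\cG$ and $v$ is steady on $(M,g)$, with the $C^\infty$-topology. The core of Theorem~\ref{T.generic} is the following statement.

\begin{proposition}\label{P.nowhere}
Let $(g_*,v_*)\in\cS$ and let $x_*$ lie on a sheared torus of~$v_*$. Suppose that either $v_*(x_*)$ and $v_0(x_*)$ are independent, or $v_0$ vanishes near~$x_*$. Then $(g_*,v_*)$ has a neighborhood $\cU\subset\cS$ whose projection to~$\cG$ is nowhere dense.
\end{proposition}

To prove it we perturb the metric in a very thin tube transverse to the tori. The perturbation varies slowly across the tori, and the shear then forces them to move very little. They move too little, in fact, to restore Newcomb's solvability condition~\cite{New} for the resonant Fourier modes. Since the perturbation must be small in~$C^\infty$, we first have to show that the unknown solution is uniformly regular along its tori.

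\subsection{Proof of Theorem~\ref{T.generic}}

The space $\cS$ is second countable, so countably many of the sets~$\cU$ cover all pairs as in Proposition~\ref{P.nowhere}. Hence a residual set of metrics occurs in no such pair.

We also require that $v_0\cdot\nabla|v_0|_g^2\neq0$ at each point~$x$ of a countable dense subset of $\{v_0\neq0\}$. For fixed~$x$ this condition is open. To see that it is dense, let $\alpha:=i_{v_0}g$ and $\alpha_t:=\alpha+t\,d\chi$, where $\chi$ is supported near~$x$ and $v_0(v_0\chi)\neq0$ at~$x$. The metrics that are given near~$x$ by
\[
\frac{\alpha_t\otimes\alpha_t}{\alpha_t(v_0)}+\Big(\frac{\alpha(v_0)}{\alpha_t(v_0)}\Big)^{1/2}\Big(g-\frac{\alpha\otimes\alpha}{\alpha(v_0)}\Big)\,,
\]
and by~$g$ elsewhere, belong to~$\cG$ for small~$t$. They change $|v_0|^2$ by $t\,v_0\chi$, which proves density.

Let $g$ satisfy both generic conditions, and consider a connected neighborhood of~$T$ foliated by sheared tori of~$v$. By the first condition, $v_0=\rho v$ there, where the smooth function~$\rho$ does not vanish on any open set. Both $\rho$ and the Bernoulli function~$F_0$ of~$v_0$ are then first integrals of~$v$. The tori with dense orbits are dense, so $\rho$ and~$F_0$ depend only on~$s$. The Euler equations for $v$ and~$\rho v$ give
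\[
F_0'=\rho^2F'+|v|^2\rho\rho'\,.
\]
If $\rho\rho'\neq0$ on an interval, then $|v|$ and~$|v_0|$ depend only on~$s$ there, against the second condition. (The speed plays the same role in~\cite{Gav} and~\cite{EFN}.) So $\rho$ is a nonzero constant, and the theorem follows. The rest of this section is the proof of Proposition~\ref{P.nowhere}.

\subsection{The perturbation}

Use the action-angle coordinates of~$v_*$ to identify a neighborhood of the torus through~$x_*$ with $\TT^2\times[-4\ell,4\ell]$, so that $x_*=(0,0)$. We take $\ell$ small, so all these tori are sheared. From now on $\curl$ and $\Div$ are the Euclidean operators in these coordinates, and metrics are regarded as matrices. We write $Q_K:=\TT^2\times K$, and the \emph{spectrum} of a function is the set of its Fourier modes $k\in\ZZ^2$ in the variable~$\theta$.

By hypothesis, near~$x_*$ there are $g_*$-orthonormal 1-forms $\sigma_1,\sigma_2$ that annihilate~$v_0$ and satisfy $\sigma_2(v_*)=0\neq\sigma_1(v_*)$ at~$x_*$. For a metric~$g$ near~$g_*$, we orthonormalize them with respect to~$g$, keep the notation, and set $h_0:=\sigma_1^2-\sigma_2^2$. If $\ell$ is small and $g,v$ are close to $g_*,v_*$, then $h_0(v,v)\geq c>0$ on a fixed neighborhood of the segment $\{\theta=0\}$.

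For $(g',v)\in\cS$ near $(g_*,v_*)$, construct action-angle coordinates of~$v$ by flowing this segment along $v$ and its vorticity and parametrizing the tori by volume. By the implicit function theorem they depend continuously on $(g',v)$ in the $C^\infty$-topology. We thus obtain a map $\Phi=\mathrm{id}+\phi:Q_{[-2\ell,2\ell]}\to Q_{(-3\ell,3\ell)}$ and frequencies $B(s),J(s)$, regarded as vector fields with zero $s$-component, such that $\Phi^*v=B$ and
\begin{equation}\label{E.pullback}
\curl\big((\Phi^*g')B\big)=J\,,\qquad \det\nabla\Phi=1\,,\qquad \phi^\theta(0,s)=0\,.
\end{equation}

Fix a constant~$C_*$ for which the frequencies of~$v_*$ and the matrix~$g_*$ satisfy the bounds~\eqref{E.hyp} of the Appendix strictly. Let $a$ be the integer given by Lemma~\ref{L.linear}, and put
\[
m:=a+4\,,\qquad r:=4(m+2)\,.
\]
We choose $\cU$ so that, for all its elements, $\phi$ is small in~$C^r$ and $g',B,J$ are $C^r$-close to their values at $(g_*,v_*)$.

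Suppose, for a contradiction, that the projection of~$\cU$ is dense in a nonempty open set $\cO\subset\cG$. Fix a metric $g\in\cO$ in this projection. Take $\psi\geq0$ in $C_c^\infty(\RR^2)$, supported in the disk of radius~$\frac14$ and with $\psi(0)=1$, and $\chi\in C_c^\infty(-4\ell,4\ell)$ equal to~$1$ on $[-3\ell,3\ell]$. For large~$\La$ set
\[
\ep:=\La^{-R}\,,\qquad \tau:=\ep\,\psi(\La\theta)\chi(s)\,,\qquad g_\La:=g+(e^\tau-1)\sigma_1^2+(e^{-\tau}-1)\sigma_2^2\,.
\]
These metrics belong to~$\cG$ and tend to~$g$ in~$C^{R-1}$. So we can fix $R\geq3m+4$ such that $g_\La\in\cO$ for all large~$\La$. There is then a pair $(g',v)\in\cU$ with $\|g'-g_\La\|_{C^m}\leq\ep^2$. With $\delta:=\ep\La^m$, it satisfies
\begin{equation}\label{E.gprime}
\|g'-g\|_{C^m}\leq C\delta\,,\qquad \|g'-g-\tau h_0\|_{C^m}\leq C\delta^2\,.
\end{equation}
Here and below, the constants $C,c>0$ never depend on~$\La$, on the pair $(g',v)$, or on the frequency parameters $\la,\nu$ introduced next.

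Let $\Phi,B,J$ be associated with this pair, and define the source term
\[
P:=\Phi^*(\tau h_0)\,B\,.
\]
Since $\phi^\theta(0,s)=0$ and $\phi$ is small, $\frac12|\theta|\leq|\Phi^\theta|\leq\frac32|\theta|$. Hence $P$ is supported in $\{|\theta|\leq1/(2\La)\}$. On this set $\pd_s^j\Phi^\theta=O(\La^{-1})$ for $j\leq a+1$, so differentiating $\psi(\La\Phi^\theta)$ in~$s$ costs no power of~$\La$. Consequently
\begin{equation}\label{E.P}
|P|\leq C\ep\,,\qquad \sum_{j\leq a+1}\|\pd_s^jP\|_{L^2}\leq C\ep\La^{-1}\,,\qquad P\cdot B\geq0\,,\qquad \int_{\TT^2}P\cdot B\,d\theta\geq c\,\ep\La^{-2}\,.
\end{equation}

\subsection{Linearization}

We compare $\Phi$ with a regularization of itself, using smoothing operators as in Moser's scheme~\cite{Mos} and a good unknown as in~\cite{Ali}. Let $S_\la$ be the Fourier multiplier in~$\theta$ with symbol $\varsigma(|k|/\la)$, where $0\leq\varsigma\leq1$ is smooth, equal to~$1$ on $[0,\frac12]$ and zero on $[1,\infty)$. These operators are bounded on each~$C^j$, uniformly in $\la\geq1$. Set
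\[
\Psi:=\mathrm{id}+S_\la\phi\,,\qquad u:=\phi-S_\la\phi\,,\qquad \xi:=(\nabla\Psi)^{-1}u\,,\qquad X:=[B,\xi]\,,\qquad Y:=[J,\xi]\,,
\]
and $\eta_K(\la):=\|u\|_{C^m(Q_K)}$. For a large number~$\nu$ with $\la\leq\nu^{3/4}$, we also put
\[
\tilde G:=\Psi^*g\,,\qquad G:=S_{\nu^{7/8}}\tilde G\,,\qquad f:=\curl(GX+P)-Y\,.
\]

\begin{lemma}\label{L.step}
Fix an integer~$n$ and compact intervals $K'\Subset K\subset[-2\ell,2\ell]$, and let $\cE:=(\eta_K(\la)+\delta)^2+\nu^{-n}$. If $\Pi$ is a multiplier with symbol $\rho(|k|/\nu)$, where $\rho\in C_c^\infty(0,\infty)$ is fixed, then
\begin{equation}\label{E.lin}
\|\Pi f\|_{C^{a+1}(Q_K)}+\|\Pi\Div X\|_{C^{a+1}(Q_K)}\leq C\cE\,.
\end{equation}
Moreover, for large~$\nu$, the part $\xi_\nu$ of~$\xi$ with spectrum in $\nu/2\leq|k|\leq4\nu$ satisfies
\begin{equation}\label{E.key}
\|\xi_\nu\|_{L^2(Q_{K'})}\leq C\nu^{-1}(\ep\La^{-1}+\cE)\,.
\end{equation}
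\end{lemma}

\begin{proof}
Write $\eta:=\eta_K(\la)$. The derivative at $t=0$ of the pullback of a tensor by $\Psi+tu$ is the Lie derivative along~$\xi$ of its pullback by~$\Psi$. Taylor's formula and~\eqref{E.gprime} therefore give, in $C^{m-1}(Q_K)$,
\begin{align*}
\Phi^*g'&=\tilde G+\cL_\xi\tilde G+\Phi^*(\tau h_0)+O(\eta^2+\delta^2)\,,\\
1&=\det\nabla\Psi+\Div(\det\nabla\Psi\;\xi)+O(\eta^2)\,.
\end{align*}
Also $\Phi^*g'-\tilde G=O(\eta+\delta)$ and $\det\nabla\Psi-1=O(\eta)$ in this norm. In particular, $\Div\xi=1-\det\nabla\Psi+O(\eta^2)$ and $\curl(\tilde GB)=J+O(\eta+\delta)$ in~$C^{m-2}$.

Insert the first expansion in~\eqref{E.pullback}, and use that $d$ commutes with~$\cL_\xi$ together with the identities
\[
(\cL_\xi\tilde G)B=\cL_\xi(\tilde GB)+\tilde GX\,,\qquad \cL_\xi i_J\mu=(\Div\xi)\,i_J\mu-i_Y\mu\,,\qquad \Div X=B\cdot\pd_\theta\Div\xi\,.
\]
Up to errors $O((\eta+\delta)^2)$ in $C^{m-3}=C^{a+1}$, we obtain
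\[
\curl(\tilde GX+P)-Y=J\det\nabla\Psi-\curl(\tilde GB)\,,\qquad \Div X=-B\cdot\pd_\theta\det\nabla\Psi\,.
\]
The metric $g$ is smooth and fixed, and $S_\la\phi$ has spectrum in $|k|\leq\la$. Hence any $j$ derivatives in~$\theta$ of $\tilde G$ or of $\det\nabla\Psi$ have $C^m$-norm at most $C_j\la^j$. As $\la\leq\nu^{3/4}$, the images under~$\Pi$ of both right-hand sides are $O(\nu^{-n})$ in~$C^{a+1}$, and $\|\tilde G-G\|_{C^m}=O(\nu^{-n})$. This proves~\eqref{E.lin}. It also shows that $G$ is bounded in~$C^m$ and that $B,J,G$ satisfy~\eqref{E.hyp}.

To prove~\eqref{E.key}, we localize and apply Lemma~\ref{L.linear}, whose notation we use. For $0\leq i\leq n+1$, choose cutoffs $\chi_i(s)$ supported in the interior of~$K$ and multipliers~$\Pi_i$ as above, with symbols supported in $\nu/8\leq|k|\leq8\nu$. We ask that $\chi_0=1$ on~$K'$, that $\rho_0=1$ on $[\frac12,4]$, and that $\chi_{i+1}$ and~$\rho_{i+1}$ equal~$1$ near the supports of $\chi_i$ and~$\rho_i$. For a field~$Z$, write $Z_i:=\chi_i\Pi_iZ$. Then $[B,\xi_i]=X_i$ and $[J,\xi_i]=Y_i$, while
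\begin{align*}
\curl(GX_i+P_i)-Y_i&=\chi_i\Pi_if+\nabla\chi_i\times\Pi_i(GX+P)+\curl\big(\chi_i[G,\Pi_i]X\big)\,,\\
\Div X_i&=\chi_i\Pi_i\Div X+\chi_i'\,\Pi_iX^s\,.
\end{align*}
Since $G$ has spectrum in $|k|\leq\nu^{7/8}$, we may replace $X$ by~$X_{i+1}$ in every term on the right except the first one of each line. Writing $\Pi_i$ as a convolution shows that $[G,\Pi_i]$ has norm $O(\nu^{-1})$ for $\|\cdot\|_{a+1}$, which compensates the curl. By~\eqref{E.P} and~\eqref{E.lin}, the quantity~$\cF$ of Lemma~\ref{L.linear} for $(\xi_i,P_i)$ is thus at most $C(\ep\La^{-1}+\cE+\|X_{i+1}\|_{a+1})$.

The second estimate in~\eqref{E.linear} now gives
\[
\|X_i\|_{a+1}\leq C\big(\ep\La^{-1}+\cE+\nu^{-1}\|X_{i+1}\|_{a+1}\big)\,.
\]
As $\|X_{n+1}\|_{a+1}\leq C$, iteration yields $\|X_1\|_{a+1}\leq C(\ep\La^{-1}+\cE)$. Since $\|DP_0\|_a\leq C\nu^{-1}\ep\La^{-1}$ by~\eqref{E.P}, the first estimate in~\eqref{E.linear}, applied to $(\xi_0,P_0)$, implies~\eqref{E.key}.
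\end{proof}

\subsection{Regularity along the tori}

The error~$\cE$ is quadratic in~$\eta_K$, so~\eqref{E.key} improves itself.

\begin{lemma}\label{L.boot}
For every $\gamma>0$ and every compact interval $K\subset(-2\ell,2\ell)$, we have $\eta_K(\la)\leq C(\la^{-\gamma}+\delta^{3/4})$ for all $\la\geq1$.
\end{lemma}

\begin{proof}
For $\gamma=1$ this follows from the $C^r$ bound on~$\phi$. Assuming it for some~$\gamma$ and all intervals, we prove it for $9\gamma/8$. Given~$K'$, choose $K\Supset K'$ and $n\geq3\gamma/2$. Let $\nu$ be large and $\la:=\nu^{3/4}$. Keeping $\la$ fixed, sum~\eqref{E.key} over the frequencies $2^j\nu$, $j\geq0$. The part of~$\xi$ with spectrum in $|k|\geq\nu/2$ is then $O(\delta+\nu^{-3\gamma/2})$ in $L^2(Q_{K'})$.

Now $u=\nabla\Psi\,\xi$, the matrix $\nabla\Psi$ is bounded and has spectrum in $|k|\leq\la\leq\nu/2$, and $u$ and~$\phi$ have the same modes with $|k|\geq\nu$. Therefore $w:=\phi-S_{2\nu}\phi$ satisfies $\|w\|_{L^2(Q_{K'})}\leq C(\delta+\nu^{-3\gamma/2})$. Since $w$ is bounded in~$H^r$ and $r=4(m+2)$, interpolation gives
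\[
\eta_{K'}(2\nu)\leq C\|w\|_{H^{m+2}(Q_{K'})}\leq C\|w\|_{L^2(Q_{K'})}^{3/4}\leq C(\delta^{3/4}+\nu^{-9\gamma/8})\,.
\]
For bounded~$\nu$ the estimate is trivial. The lemma follows by induction.
\end{proof}

\subsection{The resonant modes}

Take $\nu:=\La$, $\la:=\La^{3/4}$, $n:=R+2$, $K':=[-\ell,\ell]$ and $K:=[-\frac32\ell,\frac32\ell]$. Lemma~\ref{L.boot} with $\gamma=R$ gives $\eta_K(\la)\leq C\delta^{3/4}$. Since $R\geq3m+4$, we have $\delta^{3/2}\leq\ep\La^{-2}$. Thus $\cE\leq C\ep\La^{-2}$, and by~\eqref{E.key}
\begin{equation}\label{E.small}
\|\xi_\La\|_{L^2(Q_{K'})}\leq C\ep\La^{-2}\,.
\end{equation}
Consider the set of nearly resonant modes
\[
\cR:=\big\{(k,s)\in\ZZ^2\times K':\ \La\leq|k|\leq2\La\,,\ |k\cdot B(s)|\leq|B(s)|\big\}\,.
\]
For each~$s$, it consists of the lattice points of an annulus that lie within distance~$1$ of a line through the origin. Its measure (counting in~$k$, Lebesgue in~$s$) is therefore at least $c\La$.

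Let $k^\perp:=(-k_2,k_1,0)$, and let a hat denote Fourier coefficients in~$\theta$. The $s$-component of the definition of~$f$ reads
\[
k^\perp\cdot\widehat P=-k^\perp\cdot\widehat{GX}+(k\cdot J)\,\widehat{\xi^s}-i\widehat{f^s}\,.
\]
Furthermore,
\[
GX=B\cdot\pd_\theta(G\xi)-(B\cdot\pd_\theta G)\xi-\xi^s\,GB'\,.
\]
On~$\cR$ the symbol of $B\cdot\pd_\theta$ is bounded, and only~$\xi_\La$ contributes to these products, because $G$ has spectrum in $|k|\leq\La^{7/8}$. Plancherel's theorem, \eqref{E.lin} and~\eqref{E.small} then yield
\begin{equation}\label{E.upper}
\big\||k|^{-1}k^\perp\cdot\widehat P\big\|_{L^2(\cR)}\leq C\ep\La^{-2}\,.
\end{equation}

On the other hand, $|k\cdot\theta|\leq1$ on the support of~$P$ whenever $|k|\leq2\La$. By~\eqref{E.P}, it follows that $\mathrm{Re}\,(B\cdot\widehat P)\geq c\ep\La^{-2}$ and $|\widehat P|\leq C\ep\La^{-2}$ on~$\cR$. Since $k^\perp/|k|=\pm B/|B|+O(\La^{-1})$ there, the function in~\eqref{E.upper} has modulus at least $c\ep\La^{-2}$ on all of~$\cR$. Its norm is then at least $c\ep\La^{-3/2}$, which contradicts~\eqref{E.upper} for large~$\La$. This proves Proposition~\ref{P.nowhere}.

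\appendix

\section{An estimate for the linearized equations}

Here we prove the linear estimate used in Lemma~\ref{L.step}. It rests on a Hardy inequality whose constant decreases as one takes more derivatives across the tori. The same mechanism underlies the high-regularity estimates at radial points in microlocal analysis~\cite{Mel}.

We work on $\TT^2\times K$, with $K$ a bounded open interval, and $\|\cdot\|$ is the $L^2$-norm. Given $\nu\geq1$, let
\[
\hbar:=\nu^{-1}\,,\qquad D:=\hbar\pd_s\,,\qquad \|Z\|_j:=\sum_{i\leq j}\|D^iZ\|\,.
\]
Let $B(s),J(s)\in\RR^2$ and let $G(\theta,s)$ be a symmetric $3\times3$ matrix, all smooth, such that
\begin{equation}\label{E.hyp}
|B|+|B'|+|J|+\|G\|_{C^1}\leq C_*\,,\qquad |\det(B,B')|\geq C_*^{-1}\,,\qquad G\geq C_*^{-1}\,.
\end{equation}

\begin{lemma}\label{L.linear}
There is an integer $a\geq2$, depending only on~$C_*$, with the following property. Let $\xi,P$ be smooth compactly supported fields with spectrum in $\nu/8\leq|k|\leq8\nu$, and put
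\[
X:=[B,\xi]\,,\qquad Y:=[J,\xi]\,,\qquad \cF:=\|\curl(GX+P)-Y\|_a+\|\Div X\|_{a+1}\,.
\]
If $\nu\geq C$, then
\begin{equation}\label{E.linear}
\|\xi\|\leq C\big(\|DP\|_a+\hbar\|P\|+\hbar\cF\big)\,,\qquad \|X\|_{a+1}\leq C\big(\|P\|_{a+1}+\hbar\cF\big)\,.
\end{equation}
The constant $C$ depends only on $C_*$, $K$ and bounds for the $C^{a+2}$-norms of $B,J,G$.
\end{lemma}

\begin{proof}
We denote by $C_0$ constants that depend only on~$C_*$, and in particular not on~$a$. Set
\[
\cN:=\|X\|_{a+1}+\|\xi\|_a+\|\xi^s\|_{a+1}\,,\qquad E:=\hbar(\cN+\cF)\,.
\]

\emph{Step 1: Hardy's inequality.} Let $\zeta$ be a compactly supported function with spectrum as above, and $y:=B\cdot\pd_\theta\zeta$. We claim that, for $0\leq j\leq a+1$,
\begin{equation}\label{E.Hardy}
\|D^j\zeta\|\leq\frac{C_0}{j+1}\|D^{j+1}y\|+C\hbar\big(\|y\|_j+\|\zeta\|_j\big)\,.
\end{equation}
It suffices to treat a single Fourier mode. Put $\beta(s):=\hbar\,k\cdot B(s)$, so that $y=i\hbar^{-1}\beta\zeta$. By~\eqref{E.hyp}, $C_0^{-1}\leq\beta^2+\beta'^2\leq C_0$. With $Z:=D^j\zeta$, Leibniz's rule gives
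\[
-iD^{j+1}y=\beta\,\pd_sZ+(j+1)\beta'Z+O_{L^2}(\hbar\|\zeta\|_j)\,,\qquad \|\beta Z\|\leq C\hbar\big(\|y\|_j+\|\zeta\|_j\big)\,.
\]
Multiply the first identity by $\beta'\overline Z$ and integrate. Since
\[
\mathrm{Re}\int\beta\beta'\,\pd_sZ\,\overline Z=-\frac12\int(\beta'^2+\beta\beta'')|Z|^2\,,
\]
we obtain
\[
\big(j+\tfrac12\big)\|\beta'Z\|^2\leq C_0\|Z\|\,\|D^{j+1}y\|+C\|Z\|\big(\|\beta Z\|+\hbar\|\zeta\|_j\big)\,.
\]
Combining this with $\|Z\|^2\leq C_0(\|\beta'Z\|^2+\|Z\|\,\|\beta Z\|)$ and the bound for $\|\beta Z\|$ proves~\eqref{E.Hardy}.

\emph{Step 2: $\xi$ in terms of~$X$.} We have
\[
B\cdot\pd_\theta\xi^s=X^s\,,\qquad B\cdot\pd_\theta\xi^\theta=X^\theta+B'\xi^s\,,\qquad DX^s=\hbar\Div X-\hbar\,\pd_\theta\cdot X^\theta\,.
\]
Let $0\leq j\leq a$. By the last identity, $\|D^{j+2}X^s\|\leq C_0\|D^{j+1}X\|+E$. Applying~\eqref{E.Hardy} to~$\xi^s$ with $j+1$ in place of~$j$, we get
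\begin{equation}\label{E.xis}
\|D^{j+1}\xi^s\|\leq C_0\|D^{j+1}X\|+CE\,.
\end{equation}
Now apply~\eqref{E.Hardy} with index~$j$ to each component of~$\xi$, and use~\eqref{E.xis} for the term $B'\xi^s$. This gives
\begin{equation}\label{E.xi}
\|D^j\xi\|\leq\frac{C_0}{j+1}\|D^{j+1}X\|+CE\,.
\end{equation}

\emph{Step 3: $X$ in terms of~$\xi$.} The operator $Z\mapsto(\curl(GZ),\Div Z)$ has injective symbol, so compactly supported fields satisfy the elliptic estimate
\[
\|\nabla Z\|\leq C_0\big(\|\curl(GZ)\|+\|\Div Z\|+\|Z\|\big)\,.
\]
Take $Z=D^jX$ with $0\leq j\leq a$. In view of its spectrum, $\|Z\|_1\leq9\hbar\|\nabla Z\|$. Moreover,
\begin{gather*}
\hbar\|\curl([D^j,G]X)\|\leq C\hbar\|X\|_j\,,\qquad \hbar\|\curl D^jP\|\leq C\|D^jP\|_1\,,\\
\hbar\|D^jY\|\leq C_0\|D^j\xi\|+C\hbar\|\xi\|_j\,.
\end{gather*}
Therefore
\begin{equation}\label{E.X}
\|D^jX\|_1\leq C_0\|D^j\xi\|+C\|D^jP\|_1+CE\,.
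\end{equation}

\emph{Step 4: conclusion.} Choose $a\geq2$ so that the product of the constants~$C_0$ in~\eqref{E.xi} and~\eqref{E.X} is at most $(a+1)/2$. These two estimates with $j=a$ give $\|D^a\xi\|\leq C(\|DP\|_a+E)$. Next, \eqref{E.xi} with $j=0$ and~\eqref{E.X} with $j=1$ give
\[
\|\xi\|\leq C\big(\|D\xi\|+\|DP\|_a+E\big)\,.
\]
By the interpolation inequality $\|D^j\xi\|\leq\|\xi\|^{1-j/a}\|D^a\xi\|^{j/a}$ and Young's inequality, we infer that
\begin{equation}\label{E.last}
\|\xi\|_a\leq C\big(\|DP\|_a+E\big)\,.
\end{equation}
Together with~\eqref{E.X} and~\eqref{E.xis}, this yields $\cN\leq C(\|P\|_{a+1}+E)$. For small~$\hbar$ the term $\hbar\cN$ in~$E$ can be absorbed, so $\cN\leq C(\|P\|_{a+1}+\hbar\cF)$. This contains the second estimate in~\eqref{E.linear}, and substituting it in~\eqref{E.last} gives the first.
\end{proof}

\end{document}
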